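\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\sra}{\twoheadrightarrow}

\begin{document}

\title{Quotients of degenerate principal series and multiplicity one for theta lifts in type I}
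\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a symplectic, metaplectic, orthogonal, unitary or quaternionic unitary group over a non-archimedean local field. We determine the irreducible $G\times G$-quotients of the degenerate principal series $I(s,\chi)$, with their multiplicities, for all $s\in\C$ and all characters $\chi$. We deduce that for every dual pair of type I a non-zero small theta lift occurs exactly once in a composition series of the big theta lift.
\end{abstract}

\section{Introduction}

Fix a non-archimedean local field $F$ whose characteristic is not $2$. Let $D$ be $F$, a quadratic field extension of $F$, or the quaternion division algebra over $F$. We write $a\mapsto\bar a$ for its standard involution and $\nu$ for its module. Let $W$ be a non-degenerate hermitian or skew-hermitian space of dimension $n$ over $D$, and let $G(W)$ be its isometry group. If $W$ is symplectic, $G(W)$ may also be the metaplectic group.

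A character $\eta$ of $D^\times$ defines a Siegel degenerate principal series $I(\eta)$ of $G(W\oplus W^-)$, where $W^-$ is $W$ with the negated form. For $\eta=\chi\nu^s$ it is usually called $I(s,\chi)$. For irreducible representations $\pi,\pi'$ of $G(W)$ put
\[d_\eta(\pi,\pi')=\dim\Hom_{G(W)\times G(W^-)}\bigl(I(\eta),\,\pi\otimes\eta(\det)\pi'^\vee\bigr).\]
Kudla and Rallis \cite{KR2} proved that $d_\eta(\pi,\pi)=1$ when $\pi$ does not occur on the boundary, and conjectured it in general. The strongest results we know of are due to Droschl.

\begin{theorem}[\cite{D1}, \cite{D2}]\label{T:old}
Let $G(W)$ be symplectic, orthogonal or unitary, and let $\eta=\chi\nu^s$ with $\chi$ quadratic. Then $d_\eta(\pi,\pi)=1$. If $s\in\mathbb R_{\ge0}$, then $d_\eta(\pi,\pi')=0$ for $\pi'\not\cong\pi$.
\end{theorem}

An example in \cite{D2} shows that the second assertion can fail for $s<0$. Metaplectic and quaternionic groups are left open there, because the proof needs Howe duality in type II and the MVW-involution. In this paper we compute $d_\eta(\pi,\pi')$ for all of the above groups and all $\eta,\pi,\pi'$.

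Put $\eta^*(a)=\eta(\bar a)^{-1}$. We call $\eta$ \emph{singular} if $\eta=\chi\nu^{-t/2}$ with $\chi=\chi^*$ and $t$ a positive integer, and \emph{regular} otherwise. In Section \ref{S:weights} we attach to $\eta$ a weight function on cuspidal supports. Sign conditions on the weights of Jacquet modules then define \emph{negative} representations of $\GL_k(D)$ and \emph{semistable} representations of classical groups.

\begin{theorem}\label{T:main}
Let $G(W)$ and $\eta$ be arbitrary, and let $\pi,\pi'$ be irreducible.
\begin{enumerate}
\item We have $d_\eta(\pi,\pi)=1$ and $d_\eta(\pi,\pi')\le1$. Given $\pi$, there is at most one $\pi'\not\cong\pi$ with $d_\eta(\pi,\pi')\ne0$.
\item If $\eta$ is regular, then $d_\eta(\pi,\pi')=\delta_{\pi,\pi'}$.
\item Let $\eta=\chi\nu^{-t/2}$ be singular, let $Z$ be the character $\chi(\det)$ of $\GL_t(D)$, and let $\pi\not\cong\pi'$. Then $d_\eta(\pi,\pi')=1$ if and only if
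\[\pi\oplus\pi'\cong\soc(\rho\times Z^{\times r}\rtimes\tau),\]
where $\rho$ is negative, $r\ge1$, and $\tau$ is an irreducible semistable representation whose Jacquet modules have no constituent of the form $Z\otimes\lambda$. Such a socle is a sum of two inequivalent irreducible representations if $Z\rtimes\tau$ is reducible, and is irreducible otherwise.
\end{enumerate}
\end{theorem}

In particular the conjecture of Kudla and Rallis holds for metaplectic and quaternionic groups. For quaternionic groups in characteristic zero, the formula $d_\eta(\pi,\pi')=\delta_{\pi,\pi'}$ holds for every $\eta$ (Corollary \ref{C:irr}).

Our proof controls composition factors as well as quotients, and this leads to a sharper form of Howe duality. Let $G(W)\times H(V)$ be a dual pair of type I. Write $\Theta(\pi)$ for the big theta lift of $\pi$ and $\theta(\pi)$ for its cosocle.

\begin{theorem}\label{T:theta}
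If $\pi$ is irreducible and $\Theta(\pi)\ne0$, then $\theta(\pi)$ is irreducible and determines $\pi$. Moreover, its Jordan--H\"older multiplicity is
\[[\Theta(\pi):\theta(\pi)]=1.\]
\end{theorem}

The first sentence is Howe duality \cite{W1}, \cite{GT}, \cite{GS}, which we recover along the way. Multiplicity one was recently proved for archimedean dual pairs by Geng and Wu \cite{GW}, and for non-archimedean pairs of type II by Wu \cite{Wu}. For non-archimedean pairs of type I we know of results only for special classes of representations, such as those in \cite{CZ} and \cite{Ha}.

The arguments of \cite{Mi}, \cite{GT}, \cite{GS}, \cite{D2} and \cite{Wu} remove one highest derivative at a time, an idea due to M\'inguez. We replace this by a single decomposition of Langlands type, adapted to $\eta$. It is modelled on the semicuspidal decompositions for KLR algebras \cite{Kl}, \cite{TW}. An analogue for $I(\eta)$ of Kudla's filtration \cite{Ku} reduces Theorem \ref{T:main} to semistable representations. For these, at most one boundary orbit contributes, and we analyse it with intertwining operators, as in the theory of $R$-groups. Neither the theta correspondence nor the MVW-involution is used in the proof of Theorem \ref{T:main}.

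\section{Preliminaries}

Representations are smooth and complex. Parabolic induction and Jacquet functors are normalized. Since they are exact, Frobenius reciprocity and Bernstein's second adjointness also hold for $\Ext$-groups. We write $[\Pi]$ for the class of a representation of finite length in the Grothendieck group.

\subsection{The general linear group}

Put $G_k=\GL_k(D)$ and let $\det$ be the Dieudonn\'e determinant. For a character $\xi$ of $D^\times$ let $Z_k(\xi)$ be the character $(\xi\nu^{k/2})(\det)$ of $G_k$. We use the following facts from \cite{Ze} and \cite{MS}. The character $Z_k(\xi)$ is the socle of $\xi\nu^{1/2}\times\dots\times\xi\nu^{k-1/2}$. Its Jacquet module along the standard parabolic subgroup $P_{(a,k-a)}$ is $Z_a(\xi)\otimes Z_{k-a}(\xi\nu^a)$. A product of two such characters with unlinked segments is irreducible and independent of the order of the factors.

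We write $\sigma^*$ for the twist of a representation $\sigma$ of $G_k$ by $g\mapsto{}^t\bar g^{-1}$.

\subsection{Classical groups}

Let $q_W$ be the Witt index. For $k\le q_W$ write $W=X\oplus W_k\oplus Y$ with $X,Y$ isotropic of dimension $k$. The stabilizer of $X$ is $Q_k=Q(X)=(G_k\times G(W_k))\ltimes N(X)$, with modulus character
\begin{equation}\label{E:mod}
\delta_{Q_k}=\nu(\det)^{n-k+\kappa}.
\end{equation}
Here $\kappa=1,-1,0,\frac12,-\frac12$ for $W$ symplectic, orthogonal, unitary, quaternionic hermitian and quaternionic skew-hermitian, respectively. We denote induction from $Q_k$ by $\sigma\rtimes\tau$ and the Jacquet functor by $r_k$, with $r_k=0$ for $k>q_W$. The Jacquet functor for the opposite parabolic subgroup is obtained from $r_k$ by applying $*$ to the action of $G_k$. The character $\eta(\det)$ of $G(W)$ restricts to $(\eta\eta^*)(\det)$ on $G_k$.

We realize the metaplectic group as an extension by the group $\mu_8$ of eighth roots of unity, and split it over each $\GL(X)N(X)$ by the Schr\"odinger model for a fixed additive character $\psi$. These splittings are compatible with conjugation, flags and orthogonal sums, and those for $X$ and $Y$ agree on $G_k$. We consider genuine representations, and identify $G(W^-)$ with $G(W)$ by the isomorphism which inverts $\mu_8$. With these conventions all formulas below are the same as for linear groups.

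By the Geometric Lemma (\cite{BZ}, \cite{Ta}, \cite{HM}),
\begin{equation}\label{E:GL}
[r_k(\rho\rtimes\tau)]=\sum[\rho_1\times\sigma\times\rho_3^*\otimes\rho_2\rtimes\lambda].
\end{equation}
The sum runs over the constituents $\rho_1\otimes\rho_2\otimes\rho_3$ and $\sigma\otimes\lambda$ of Jacquet modules of $\rho$ and $\tau$ for which the sizes of $\rho_1,\sigma,\rho_3$ add up to $k$. It comes from a filtration indexed by Bruhat cells.

\subsection{Semistable representations}\label{S:weights}

Let $h$ be the characteristic function of the set $\{\eta,\eta^*\}$. The \emph{weight} of a character $\xi$ of $D^\times$ is
\[w(\xi)=h(\xi\nu^{-1/2})-h(\xi\nu^{1/2}).\]
All other cuspidal representations have weight $0$. The weight of an irreducible representation $\sigma$ of $G_k$ is the sum of the weights in its cuspidal support. Then $w(\sigma^*)=-w(\sigma)$. For $j\ge1$ a telescoping sum gives
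\begin{equation}\label{E:wZ}
w(Z_j(\eta))=\begin{cases}0&\text{if }\eta^*=\eta\nu^j,\\1&\text{otherwise,}\end{cases}
\end{equation}
and likewise with $\eta$ and $\eta^*$ exchanged. The first case occurs exactly when $\eta=\chi\nu^{-t/2}$ is singular and $j=t$.

We also speak of the weights of a representation of $G_k$ that is killed by a finite product of maximal ideals of the Bernstein centre. They are the weights of the corresponding cuspidal supports. If two representations of a product $G_k\times G'$ have disjoint sets of weights, the action of the centre shows that all $\Ext$-groups between them vanish.

Let $\Pi$ be a representation of $G(W)$ of finite length. A \emph{prefix} of $\Pi$ is an irreducible representation $\sigma$ of some $G_k$, $k\ge0$, such that $r_k(\Pi)$ has a constituent $\sigma\otimes\lambda$. We call $\Pi$ \emph{semistable} if all its prefixes have weight $\ge0$. An irreducible representation $\rho$ of $G_k$, $k\ge0$, is \emph{negative} if $w(\rho_2)<0$ for every constituent $\rho_1\otimes\rho_2$ of its Jacquet module along $P_{(k-a,a)}$, for all $1\le a\le k$.

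For an irreducible representation $\sigma$ of $G_k$ put $e(\sigma)=(w(\sigma),k)$, and order such pairs lexicographically. Let $e(\Pi)$ be the minimum of $e$ on the prefixes of $\Pi$. For $e=(c,k)$ let $r_e(\Pi)$ be the direct summand of weight $c$ of $r_k(\Pi)$. The functor $r_e$ is exact.

\begin{lemma}\label{L:class}
Let $\rho$ be negative, let $\tau$ be semistable, and put $e=e(\rho)$.
\begin{enumerate}
\item All prefixes $\sigma$ of $\rho\rtimes\tau$ satisfy $e(\sigma)\ge e$, and
\[[r_e(\rho\rtimes\tau)]=[r_e(\rho^*\rtimes\tau)]=[\rho\otimes\tau].\]
\item If $\tau$ is irreducible, so is $L(\rho,\tau)=\soc(\rho\rtimes\tau)$. We have $e(L(\rho,\tau))=e$, and $e(\lambda)>e$ for all constituents $\lambda$ of $(\rho\rtimes\tau)/L(\rho,\tau)$.
\item Every irreducible representation is $L(\rho,\tau)$ for a unique pair $(\rho,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A term of \eqref{E:GL} has weight $w(\rho_1)+w(\sigma)-w(\rho_3)\ge w(\rho_1)$, and $w(\rho_1)>w(\rho)$ unless $\rho_1=\rho$. The terms for $\rho^*\rtimes\tau$ have first factor $\rho_3^*\times\sigma\times\rho_1$, so the same estimate applies. This proves (1). By Frobenius reciprocity, $r_e$ is non-zero on every non-zero subrepresentation of $\rho\rtimes\tau$. This gives (2) and the uniqueness in (3).

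Given an irreducible $\pi$, choose an irreducible quotient $\rho\otimes\tau$ of $r_{e(\pi)}(\pi)$, so that $\pi\hra\rho\rtimes\tau$. If $\rho_1\otimes\rho_2$ occurs in a Jacquet module of $\rho$ and $\rho_2$ has positive size, then $\rho_1$ is a shorter prefix of $\pi$. Hence $w(\rho_1)>w(\rho)$, and $\rho$ is negative. A prefix $\sigma$ of $\tau$ gives a prefix of $\pi$ of weight $w(\rho)+w(\sigma)$, so $\tau$ is semistable.
\end{proof}

\subsection{Degenerate principal series}

Let $\WW$ be a split space of dimension $2d$ and $\xi$ a character of $D^\times$. The representation $I_\WW(\xi)=\xi(\det)\rtimes\mathbf 1$ of $G(\WW)$ is the space of sections of an equivariant line bundle $\LL$ on the set of Lagrangians of $\WW$. An element $g\in Q(L)$ acts on the fibre at $L$ by
\begin{equation}\label{E:fibre}
(\xi\nu^{(d+\kappa)/2})(\det g|_L).
\end{equation}
In this notation $I(\eta)=I_{W\oplus W^-}(\eta)$. Let $S(W)$ be the (genuine) compactly supported regular representation of $G(W)\times G(W^-)$, with the second factor twisted by $\xi(\det)$.

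\begin{prop}[{see \cite{KR2} for $a=0$}]\label{P:rank}
As a representation of $G(W_a)\times G(W^-)$, the space $I_{W_a\oplus W^-}(\xi)$ has an increasing filtration with subquotients
\[\Sigma_j=\Ind_{Q_j\times Q_{j+a}}\bigl(Z_j(\xi\nu^{a/2})\otimes Z_{j+a}(\xi\nu^{-a/2})\otimes S(W_{j+a})\bigr),\quad 0\le j\le q_W-a.\]
\end{prop}

\begin{proof}
By Witt's theorem the orbits of Lagrangians are indexed by $j=\dim(L\cap W_a)$, and $j=0$ is the open orbit. Each orbit contains a Lagrangian $X\oplus X'\oplus\Delta W_{j+a}$ with $X\subset W_a$ and $X'\subset W^-$ of dimensions $j$ and $j+a$. Its stabilizer is the preimage in $Q(X)\times Q(X')$ of the diagonal $G(W_{j+a})$. Now apply \eqref{E:fibre} with $d=n-a$, and normalize using \eqref{E:mod}.
\end{proof}

For a representation $\Pi$ of $G(W)$ of finite length put
\[\Psi(\Pi)=\Hom_{G(W)}(I(\eta),\Pi)_{\mathrm{sm}}\otimes\eta(\det),\]
where we take smooth vectors for $G(W^-)=G(W)$. The functor $\Psi$ is left exact, and
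\begin{equation}\label{E:d}
d_\eta(\pi,\pi')=\dim\Hom_{G(W)}(\pi',\Psi(\pi)).
\end{equation}
With $\Sigma_0=S(W)$ in place of $I(\eta)$, the same construction gives the identity functor. We write $\Psi$ also for the corresponding functors for the spaces $W_k$.

\begin{prop}\label{P:commute}
If $\rho$ is negative and $\tau$ has finite length, then $\Psi(\rho\rtimes\tau)\cong\rho\rtimes\Psi(\tau)$.
\end{prop}

\begin{proof}
Let $\rho$ be a representation of $G_k=\GL(X)$. By Frobenius reciprocity we have to study $r_k(I(\eta))$, taken for the first factor. Write $\WW=W\oplus W^-=X\oplus\WW_k\oplus Y$ with $\WW_k=W_k\oplus W^-$. Let $\NN$ be the unipotent radical of the stabilizer of $X$ in $G(\WW)$. The map $g\mapsto f_g=(g-1)|_{\WW_k}$ is a homomorphism of $\NN$ onto $\Hom_D(\WW_k,X)$. The subgroup $N(X)$ of $G(W)$ consists of those $g$ for which $f_g$ vanishes on $W^-$.

Hence $I(\eta)_{N(X)}$ is a representation of the abelian group $\Hom_D(W^-,X)$. By Fourier transform it is the space of compactly supported sections of a sheaf on $\Hom_D(X,W^-)$, equivariant for $G_k\times G(W_k)\times G(W^-)$. The stalk $I^\phi$ at $\phi$ is the space of coinvariants of $I(\eta)$ for the character $\psi_\phi(g)=\psi(\mathrm{tr}_F(f_g\circ\phi))$ of $\NN$.

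\emph{Step 1: the stalks.} Filter $I(\eta)$ according to $i=\dim(L\cap X)$. Each $\NN$-orbit in the $i$-th stratum contains exactly one Lagrangian of the form
\[L=X_1\oplus\bar L\oplus(X_1^\perp\cap Y),\]
where $X_1\subset X$ has dimension $i$ and $\bar L$ is a Lagrangian of $\WW_k$. For $\phi=0$ the Geometric Lemma and \eqref{E:mod} show that the $i$-th graded piece of $I^\phi$ is
\begin{equation}\label{E:stalk}
\delta_{Q_k}^{1/2}\cdot\bigl(Z_i(\eta)\times Z_{k-i}(\eta^*)\bigr)\otimes I_{\WW_k}(\eta\nu^{i-k/2}),
\end{equation}
where $Q_k$ is the parabolic subgroup of $G(W)$. This is the space of sections of a line bundle on the set of pairs $(X_1,\bar L)$.

The image of the stabilizer $\NN_L$ in $\Hom_D(\WW_k,X)$ is $\{f:f(\bar L)\subset X_1\}$. So $\psi_\phi$ is trivial on $\NN_L$ if and only if
\begin{equation}\label{E:supp}
X_1\subset\ker\phi\quad\text{and}\quad\phi(X)\subset\bar L.
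\end{equation}
Twisted coinvariants are computed by integrating over the $\NN$-orbits. An orbit contributes nothing unless \eqref{E:supp} holds. If it holds, the orbit contributes the fibre $\LL_L$ twisted by the invariant measures on the orbit, and this line does not depend on $\phi$. Therefore the $i$-th graded piece of $I^\phi$ is obtained from \eqref{E:stalk} by restricting sections to the closed set \eqref{E:supp}. This description is equivariant for the stabilizer of $\phi$.

\emph{Step 2: non-injective $\phi$.} Let $X_0=\ker\phi$ have dimension $a\ge1$, and let $P=P_{(a,k-a)}$ be its stabilizer in $G_k$. The unipotent radical of $P$ and the factor $G_a=\GL(X_0)$ fix $\phi$. By Step 1 the former acts trivially on the graded pieces of $I^\phi$, hence on $I^\phi$. The latter acts on them through multiples of
\[(\delta_{Q_k}\delta_P)^{1/2}\cdot\bigl(Z_i(\eta)\times Z_{a-i}(\eta^*)\bigr),\qquad 0\le i\le a.\]
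Thus the subquotient of $r_k(I(\eta))$ supported on the maps of rank $k-a$ has the form $\Ind_P^{G_k}(A)$, and by \eqref{E:wZ} all $G_a$-weights of $A$ are $\ge0$. Since $\rho$ is negative, all $G_a$-weights of its Jacquet module along the opposite of $P$ are $<0$. By second adjointness,
\[\Ext^\bullet_{G_k\times G(W_k)}(\Ind_P^{G_k}(A),\rho\otimes\tau)=0.\]
We may therefore replace $r_k(I(\eta))$ by its subrepresentation supported on the injective maps.

\emph{Step 3: injective $\phi$.} Here \eqref{E:supp} forces $i=0$, and forces $X'=\phi(X)$ to be isotropic. Such maps form a single $G(W^-)$-orbit. The Lagrangians $\bar L\supset X'$ correspond to the Lagrangians of $W_k\oplus W_k^-$. By \eqref{E:stalk} and \eqref{E:fibre}, the stalk is $I_{W_k\oplus W_k^-}(\eta)$. The group $N(X')$ acts trivially on it, and the diagonal $G_k\subset\GL(X)\times\GL(X')$ acts by
\[\delta_{Q(X)}^{1/2}\,(\eta^*\nu^{k/2})(\det)\cdot\delta_{Q(X')}^{1/2}\,(\eta\nu^{-k/2})(\det).\]
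So the subrepresentation in question is
\[\Ind_{Q(X')}^{G(W^-)}\bigl(C_c^\infty(G_k)\otimes I_{W_k\oplus W_k^-}(\eta)\bigr),\]
with the action of $\GL(X')$ on $C_c^\infty(G_k)$ twisted by $(\eta\eta^*)(\det)$. Applying $\Hom_{G_k\times G(W_k)}(-,\rho\otimes\tau)_{\mathrm{sm}}$ and twisting by $\eta(\det)$ gives $\rho\rtimes\Psi(\tau)$.
\end{proof}

\section{Singular characters}

In this section $\eta=\chi\nu^{-t/2}$ is singular. We put $Z=Z_t(\eta)=\chi(\det)$ and $T\tau=Z\rtimes\tau$. Note that $\chi$ is unitary and $w(Z)=0$.

\subsection{Jacquet modules}

For semistable $\Pi$, let $E(\Pi)$ be the direct summand of $r_t(\Pi)$ on which $G_t$ has the same cuspidal support as $Z$.

Every prefix $\sigma$ of $\Pi$ with this support equals $Z$. Indeed, embed $\sigma$ in a product of the characters $\eta\nu^{j-1/2}$, $1\le j\le t$. If $\sigma\not\cong Z$, some $\eta\nu^{j+1/2}$ precedes $\eta\nu^{j-1/2}$. By exchanging unlinked factors we can move all of $\eta\nu^{j+1/2},\dots,\eta\nu^{t-1/2}$ to the front. This gives a prefix of $\Pi$ of weight $w(Z)-w(Z_j(\eta))=-1$, which is impossible.

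Consequently $G_t$ acts unipotently on $Z^{-1}\otimes E(\Pi)$. Compact subgroups then act trivially, so the action factors through $\nu(\det)$. Fix a central element $z\in G_t$ with $\gamma=\nu(\det z)\ne1$, and put $x=Z(z)^{-1}z-1$. We regard $E(\Pi)$ as a representation of $G(W_t)$ with the nilpotent endomorphism $x$. It is semistable because $w(Z)=0$. With $J(\Pi)=\ker x$, the two adjunctions read
\begin{equation}\label{E:adj}
\Hom(\Pi,T\tau)=\Hom(E(\Pi)/xE(\Pi),\tau),\qquad\Hom(T\tau,\Pi)=\Hom(\tau,J(\Pi)).
\end{equation}

Let $\tau$ be semistable. In \eqref{E:GL} for $T\tau$ the first factors are $Z_a(\eta)\times\sigma\times Z_c(\eta)$, with $a+c\le t$ and $\sigma$ a prefix of $\tau$. By \eqref{E:wZ} their weights are $\ge0$, and are $>0$ unless $a,c\in\{0,t\}$. Thus $T\tau$ is semistable, and only three cells contribute to $E(T\tau)$. The open cell gives an injection $\iota\colon\tau\to E(T\tau)$, which is the unit of the second adjunction. The closed cell gives a surjection $p\colon E(T\tau)\to\tau$, and $\ker p/\operatorname{im}\iota\cong TE(\tau)$. In particular
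\begin{equation}\label{E:rec}
[E(T\tau)]=2[\tau]+[TE(\tau)].
\end{equation}

\subsection{Intertwining operators}

We use the meromorphic continuation and the factorization of standard intertwining operators; see \cite[IV]{W2}, and \cite{Li} for covering groups. Let $\OO=\C[[u]]$, and let $T_u\tau=Z\nu^u\rtimes\tau$ be the induced representation with coefficients in $\OO$. The Laurent expansion of the standard operator is a map $A_\tau(u)\colon T_u\tau[1/u]\to T_{-u}\tau[1/u]$. If $\tau$ is irreducible, $A_\tau(-u)A_\tau(u)$ is a scalar. We say that $\tau$ has \emph{order} $k$ if $u^kA_\tau(u)$ is holomorphic and bijective at $u=0$.

\begin{lemma}\label{L:order}
If $\tau$ has order $k$, then every non-zero direct summand of $T\tau$ has order $k+2$.
\end{lemma}

\begin{proof}
Up to a unit of $\OO$, the operator $A_{T\tau}(u)$ is the composite
\[Z\nu^u\times Z\rtimes\tau\to Z\times Z\nu^u\rtimes\tau\to Z\times Z\nu^{-u}\rtimes\tau\to Z\nu^{-u}\times Z\rtimes\tau.\]
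The middle arrow is induced from $A_\tau(u)$. The outer arrows are induced from twists of the standard operator $Z\nu^u\times Z\to Z\times Z\nu^u$ of $G_{2t}$. Its leading coefficient at $0$ is bijective, since $Z\times Z$ is irreducible. After a twist by $\chi^{-1}$, the order of its pole can therefore be read off from the spherical vector. By the Gindikin--Karpelevich formula this vector is multiplied by
\[\prod_{1\le i,j\le t}\frac{1-q_D^{-(u+i-j+1)}}{1-q_D^{-(u+i-j)}},\]
where $q_D$ is the size of the residue field of $D$. The pole has order $t-(t-1)=1$. So $T\tau$ has order $k+2$, and so do its summands, by functoriality.
\end{proof}

Let $\tau$ be irreducible and semistable, with $x^\ell E(\tau)=0$. The Bernstein centre of $G_t$ decomposes $r_t(T_u\tau)$ according to cuspidal supports modulo $u$. Let $M$ be the summand with $M/uM=E(T\tau)$. The same three cells give maps $\iota\colon\tau\otimes\OO\to M$ and $p\colon M\to\tau\otimes\OO$. The group $G_t$ acts by $Z\nu^{-u}$ on the source of $\iota$ and by $Z\nu^u$ on the target of $p$. Thus $x$ acts on them by $a_-$ and $a_+$, where $a_\pm=\gamma^{\pm u}-1$. Moreover $x^\ell$ kills $\ker p/\operatorname{im}\iota\cong T_uE(\tau)$. Hence $(x-a_+)x^\ell$ maps $M$ into $\operatorname{im}\iota$.

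By Frobenius reciprocity $A_\tau(u)$ corresponds to a map $p'\colon M\to\tau\otimes\OO[1/u]$ with $p'x=a_-p'$. As $A_\tau(u)$ is given by integration over the open cell, $p'\iota$ is the identity for a suitable Haar measure. It follows that
\[(x-a_+)x^\ell=\iota p'(x-a_+)x^\ell=(a_--a_+)a_-^\ell\cdot\iota p'.\]
The scalar $(a_--a_+)a_-^\ell$ vanishes to order exactly $\ell+1$. So $u^{\ell+1}A_\tau(u)$ is holomorphic at $0$, and its value $B$ there satisfies
\begin{equation}\label{E:key}
x^{\ell+1}=c\cdot\iota\circ p\circ E(B)\quad\text{on }E(T\tau),\qquad c\in\C^\times.
\end{equation}
We say that $\tau$ has \emph{level} $\ell$ if $x^\ell E(\tau)=0$ and $\tau$ has order $\ell+1$.

\begin{lemma}\label{L:level}
Let $\tau$ be irreducible and semistable of level $\ell$. Then $T\tau$ is irreducible of level $\ell+2$, and $x^{\ell+1}E(T\tau)\cong\tau$.
\end{lemma}

\begin{proof}
Let $K\subset T\tau$ be a non-zero subrepresentation. As $B$ is bijective, $BK\ne0$, and so $p(E(BK))=\tau$ by Frobenius reciprocity. Now \eqref{E:key} gives $x^{\ell+1}E(K)=\operatorname{im}\iota$. Hence the map $T\tau\to T\tau/K$ is adjoint to the zero map, and $K=T\tau$. Since $x\iota=0$, we also get $x^{\ell+2}E(T\tau)=0$. The order of $T\tau$ is $\ell+3$ by Lemma \ref{L:order}.
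\end{proof}

\begin{lemma}\label{L:base}
Let $\tau$ be irreducible and semistable with $E(\tau)=0$. Then either $\tau$ has level $0$, or $T\tau=\tau_1^+\oplus\tau_1^-$, where the $\tau_1^\pm$ are inequivalent irreducible representations of level $1$ with $E(\tau_1^\pm)\cong\tau$.
\end{lemma}

\begin{proof}
Apply the above with $\ell=0$. If $B\ne0$, then $x\ne0$ on $E(T\tau)$ by \eqref{E:key}, so $J(T\tau)\cong\tau$ by \eqref{E:rec}. Then $\End(T\tau)=\C$ by \eqref{E:adj}. Thus $B$ is bijective and $\tau$ has level $0$.

Suppose that $B=0$, so that $A_\tau(u)$ is holomorphic at $0$. We claim that $A_\tau(0)$ is bijective. Let $\tau$ be a representation of $G(W_t)$, and consider the family $\mathcal I_u=I_{W_t\oplus W^-}(\chi\nu^u)$. Multiply the standard operator $\mathcal I_u\to\mathcal I_{-u}$ by a power of $u$ so that it becomes holomorphic and non-zero at $0$. For small imaginary $u\ne0$ both representations are unitary and have only scalar endomorphisms, so the operator is a multiple of an isometry. By continuity the same holds at $u=0$. Its value there is therefore injective, and bijective by admissibility. Passing to coefficients in $\OO$, we obtain an $\OO$-linear isomorphism $\mathcal I_u/u^2\cong\mathcal I_{-u}/u^2$.

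Apply $\Hom_{G(W_t)}(-,\tau)_{\mathrm{sm}}\otimes\chi(\det)$ and use Proposition \ref{P:rank} with $a=t$. For $j\ge1$ the character $Z_j(\chi\nu^{t/2})=Z_j(\eta^*)$ has weight $1$, while the opposite Jacquet modules of $\tau$ have weights $\le0$. So all $\Ext$-groups from these strata to $\tau$ vanish. The open stratum yields an $\OO$-linear isomorphism
\[T_u\tau/u^2\cong T_{-u}\tau/u^2.\]
Since $p'$ is holomorphic, $(p,p')$ identifies $M$ with $(Z\nu^u\otimes\tau)\oplus(Z\nu^{-u}\otimes\tau)$. Our isomorphism thus corresponds to $c_1p+c_2p'$ with $c_1,c_2\in\OO/u^2$ and $c_1(a_+-a_-)=0$. Then $c_1$ is divisible by $u$, and the isomorphism reduces modulo $u$ to a multiple of $A_\tau(0)$. This proves the claim.

Now $E(T\tau)=\tau\oplus\tau$ with $x=0$, and $\End(T\tau)$ has the basis $1,A_\tau(0)$. As $A_\tau(0)^2$ is a non-zero scalar, $T\tau$ is the sum of two non-zero eigenspaces $\tau_1^\pm$. By \eqref{E:adj}, $E$ is non-zero on all non-zero subrepresentations and quotients of $T\tau$. So $E(\tau_1^\pm)\cong\tau$, and the $\tau_1^\pm$ are irreducible. They are inequivalent because $\dim\End(T\tau)=2$, and they have order $2$ by Lemma \ref{L:order}.
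\end{proof}

\begin{prop}\label{P:string}
Let $\tau$ be irreducible and semistable with $E(\tau)=0$, and let $r\ge1$. If $T\tau$ is irreducible, so is $T^r\tau$. Otherwise $T^r\tau$ is a sum of two inequivalent irreducible representations. Every irreducible summand $\pi$ of $T^r\tau$ satisfies
\[[J(\pi)]=[E(\pi)/xE(\pi)]=[T^{r-1}\tau]\qquad\text{and}\qquad TJ(\pi)\cong T^r\tau.\]
All irreducible semistable $\pi$ with $E(\pi)\ne0$ arise in this way.
\end{prop}

\begin{proof}
The last assertion follows by repeated use of \eqref{E:adj}. The kernel and cokernel of $x$ always have the same class. We will also use that $x$ maps each \emph{layer} $x^iE(\pi)/x^{i+1}E(\pi)$ onto the next one.

Suppose that $\tau$ has level $0$. By Lemma \ref{L:level}, $\tau_r=T^r\tau$ is irreducible of level $2r$, and $x^{2r-1}E(\tau_r)\cong\tau_{r-1}$. By \eqref{E:rec}, $[E(\tau_r)]=2r[\tau_{r-1}]$. Hence each of the $2r$ layers is $\tau_{r-1}$, and $J(\tau_r)\cong\tau_{r-1}$.

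In the other case of Lemma \ref{L:base}, $\tau_r^\pm=T^{r-1}\tau_1^\pm$ is irreducible of level $2r-1$. The case $r=1$ is clear, so let $r\ge2$. Then $x^{2r-2}E(\tau_r^\pm)\cong\tau_{r-1}^\pm$, and \eqref{E:rec} gives by induction
\[[E(\tau_r^\pm)]=(2r-1)[\tau_{r-1}^\pm]+[\tau_{r-1}^\mp].\]
In particular $\tau_r^+\not\cong\tau_r^-$. Each of the $2r-1$ layers contains $\tau_{r-1}^\pm$, and so contains it exactly once. The constituent $\tau_{r-1}^\mp$ lies in some layer, hence in the top one. Therefore $[J(\tau_r^\pm)]=[\tau_{r-1}^+]+[\tau_{r-1}^-]$, and $TJ(\tau_r^\pm)$ has the two constituents $\tau_r^+$ and $\tau_r^-$. The unit and counit of the adjunction show that $T\lambda$ is a direct summand of $TJT\lambda$. Taking $\lambda=\tau_{r-1}^\pm$, we see that $TJ(\tau_r^\pm)$ is semisimple.
\end{proof}

\subsection{The open orbit}

\begin{lemma}\label{L:open}
Every $G(W)$-morphism $I(\eta)\to Z\rtimes\tau$ vanishes on $\Sigma_0$.
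\end{lemma}

\begin{proof}
Write $W=X\oplus W_t\oplus Y$ and $W^-=X'\oplus W_t^-\oplus Y'$. By Frobenius reciprocity it suffices to show that a linear form $\Lambda$ on $I(\eta)$ vanishes on $\Sigma_0$ if it is $N(X)$-invariant and transforms under $\GL(X)$ by $\delta_{Q_t}^{1/2}Z$.

Let $\NN$ be the unipotent radical of the stabilizer of $X\oplus X'$ in $G(W\oplus W^-)$. For $b\in\Hom_D(Y',X)\cong M_t(D)$ let $n(b)\in\NN$ act trivially on $W_t\oplus W_t^-$, by $y'\mapsto y'+by'$ on $Y'$, and by the dual formula on $Y$. These elements are central in $\NN$. Let $\Omega$ be the union of the $\NN$-orbits of the Lagrangians $Y\oplus Y'\oplus\bar L$, where $\bar L\subset W_t\oplus W_t^-$ is the graph of an isometry of $W_t$. This set is open. The stabilizer in $\NN$ of such a Lagrangian is mapped isomorphically onto the group of maps $W_t\oplus W_t^-\to X\oplus X'$ vanishing on $\bar L$. Since $\bar L$ is a graph, $\Hom_D(W_t,X)\oplus\Hom_D(W_t^-,X')$ is a complement to this group. Hence $N(X)\times N(X')\times n(M_t(D))$ acts simply transitively on each orbit. A point of $\Omega$ lies in the open $G(W)\times G(W^-)$-orbit if and only if its coordinate $b$ is invertible.

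Integration over $N(X)$ identifies the $N(X)$-coinvariants of the compactly supported sections over $\Omega$ with $C_c^\infty(M_t(D))\otimes U$, for a vector space $U$. An element of $\GL(X)$ acts by left translation on $M_t(D)$, multiplied by a character. By \eqref{E:fibre} and \eqref{E:mod} this character is
\[(\eta^*\nu^{-(n+\kappa)/2})(\det)\cdot\delta_{Q_t}=\delta_{Q_t}^{1/2}Z.\]
So each vector of $U$ turns $\Lambda$ into a left $G_t$-invariant distribution on $M_t(D)$.

Such a distribution vanishes on $G_t$, by the following classical argument. Let $\mathfrak o$ be the maximal order of $D$ and $\mathfrak p$ its maximal ideal. With $\mu$ the M\"obius function of the poset of lattices between $\mathfrak p^{\oplus t}$ and $\mathfrak o^{\oplus t}$, we have
\[1_{\GL_t(\mathfrak o)}=\sum_{\Gamma}\mu(\Gamma,\mathfrak o^{\oplus t})\,1_{\{b\,:\,b\mathfrak o^{\oplus t}\subset\Gamma\}}.\]
The functions on the right are left translates of $1_{M_t(\mathfrak o)}$, and the coefficients add up to $0$. So the distribution kills $1_{\GL_t(\mathfrak o)}$. Its restriction to $G_t$ is a multiple of a Haar measure, and is therefore zero.

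Thus $\Lambda$ vanishes on the intersection of $\Omega$ with the open orbit. The same holds for all $G(W^-)$-translates of $\Lambda$, and $G(W^-)$ is transitive on the open orbit.
\end{proof}

\section{Quotients of the degenerate principal series}

We return to an arbitrary character $\eta$, and set $E=0$ if $\eta$ is regular.

\begin{theorem}\label{T:Psi}
Let $\pi=L(\rho,\pi_0)$ be an irreducible representation of $G(W)$.
\begin{enumerate}
\item If $E(\pi_0)=0$, then $\Psi(\pi_0)\cong\pi_0$. If $\pi_0\subset T^r\tau$ as in Proposition \ref{P:string}, then $\Psi(\pi_0)\cong T^r\tau$.
\item The representation $\Psi(\pi)$ embeds in $\rho\rtimes\Psi(\pi_0)$ and has the same socle. Each summand of this socle occurs once in a composition series of $\Psi(\pi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Use Proposition \ref{P:rank} with $a=0$. The opposite Jacquet modules of $\pi_0$ have weights $\le0$. By \eqref{E:wZ} and second adjointness, $\Ext^\bullet_{G(W)}(\Sigma_j,\pi_0)=0$ for $j\ge1$, except possibly when $\eta$ is singular and $j=t$. If $E(\pi_0)=0$, these groups vanish for $j=t$ too, by comparing cuspidal supports. In that case only $\Sigma_0$ contributes, and $\Psi(\pi_0)\cong\pi_0$.

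If $\pi_0\subset T^r\tau$ with $r\ge1$, Lemma \ref{L:open} gives
\[\Hom_{G(W)}(I(\eta),\pi_0)=\Hom_{G(W)}(I(\eta)/\Sigma_0,\pi_0)\cong\Hom_{G(W)}(\Sigma_t,\pi_0).\]
By second adjointness and $\eta\eta^*=\chi^2$ we get $\Psi(\pi_0)\cong TJ(\pi_0)$, which is $T^r\tau$ by Proposition \ref{P:string}. This proves (1).

Put $C=(\rho\rtimes\pi_0)/\pi$. Proposition \ref{P:commute} gives an exact sequence
\[0\to\Psi(\pi)\to\rho\rtimes\Psi(\pi_0)\to\Psi(C).\]
By (1), $\Psi(\pi_0)$ is semistable, semisimple and multiplicity-free. Lemma \ref{L:class} shows that all constituents $\lambda$ of the middle term satisfy $e(\lambda)\ge e(\pi)$. It also shows that the summands of its socle have $e(\lambda)=e(\pi)$ and multiplicity one. In particular, all constituents $\lambda$ of $\Psi(\pi)$ satisfy $e(\lambda)\ge e(\pi)$, for every irreducible $\pi$. Apply this to the constituents of $C$. By left exactness and Lemma \ref{L:class}(2), all constituents $\lambda$ of $\Psi(C)$ satisfy $e(\lambda)>e(\pi)$. So the socle of the middle term maps to zero in $\Psi(C)$, and (2) follows.
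\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By \eqref{E:d}, $d_\eta(\pi,\pi')$ is the multiplicity of $\pi'$ in $\soc\,\Psi(\pi)$. By Theorem \ref{T:Psi} and Proposition \ref{P:string} this socle is $\pi$, unless $\pi=L(\rho,\tau_r^\pm)$ with $T\tau$ reducible. In that case it is
\[\soc(\rho\rtimes T^r\tau)=L(\rho,\tau_r^+)\oplus L(\rho,\tau_r^-),\]
and the two summands are inequivalent by Lemma \ref{L:class}(3).
\end{proof}

\begin{cor}\label{C:irr}
We have $d_\eta(\pi,\pi')=\delta_{\pi,\pi'}$ for all $\pi,\pi'$, unless $\eta$ is singular, $t\le q_W$, and $I(\eta)$ is reducible under $G(W\oplus W^-)$. If $D$ is a quaternion algebra and $F$ has characteristic zero, the formula holds for every $\eta$.
\end{cor}

\begin{proof}
Let $\eta$ be singular. If $t>q_W$, then $E=0$. If $I(\eta)$ is irreducible, it is isomorphic to $I(\eta^*)$, and $\eta^*$ is regular. In the quaternionic case $\eta=\chi|\mathrm{Nrd}|^{-t}$. By \cite{Ya}, for $\chi$ unitary and $s$ real, $I(\chi|\mathrm{Nrd}|^s)$ can be reducible only if $s\in\frac12+\ZZ$.
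\end{proof}

\begin{rem}
Let $G(W)$ be symplectic, $\chi\ne1$ quadratic and $s$ real. Then $d_{\chi\nu^s}(\pi,\pi')=\delta_{\pi,\pi'}$ holds for all $\pi,\pi'$ if and only if $-2s$ is not an odd integer in $[1,n/2]$. Indeed, by \cite{KR1} the representation $I(\chi\nu^{-t/2})$ is irreducible for even $t$, while $Z\rtimes\mathbf1$ is reducible for odd $t$. In the second case take $r=1$, $\tau=\mathbf1$ and $\rho=(\eta\nu^{-1/2})^{\times(n/2-t)}$ in Theorem \ref{T:main}(3).
\end{rem}

\section{Howe duality and multiplicity one in type I}

Let $G(W)\times H(V)$ be a dual pair of type I with $\dim V=m$. As usual, a symplectic group is replaced by its cover when the other space has odd dimension. The constant in \eqref{E:mod} for $V$ is $-\kappa$. Let $\omega=\omega_{W,V}$ be the Weil representation attached to $\psi$ and to splitting characters $\chi_V=\chi_V^*$ and $\chi_W=\chi_W^*$, as in \cite{GT} and \cite{GS}. For $\Pi$ of finite length put $\Theta(\Pi)=(\omega\otimes\Pi^\vee)_{G(W)}$. We use the same symbol for the lift from $H(V)$, and $\overline\Theta$ for the lifts defined by the complex conjugate $\overline\omega$. Put
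\[t=n+\kappa-m,\qquad\eta_V=\chi_V\nu^{-t/2}.\]
Exchanging $W$ and $V$ replaces $t$ by $-t$. We need the following known results.

\begin{enumerate}
\item[(A)] $\Theta(\Pi)$ has finite length \cite{Ku}.
\item[(B)] For irreducible $\tau$, $\Theta(\tau)\ne0$ if and only if $\overline\Theta(\tau^\vee)\ne0$. See \cite[Lemma 1.1]{GS}, which rests on \cite{SZ}.
\item[(C)] Let $R=(\omega\otimes\overline\omega)_{H(V)}$, with the action of $G(W^-)$ twisted by $\chi_V(\det)$. Then $R$ is the restriction of a $G(W\oplus W^-)$-subrepresentation of $I(\eta_V)$. If $t\ge0$, it is also a quotient of $I(\eta_V^*)$. See \cite[\S4]{GT} and \cite[Lemma 2.2]{GS}.
\item[(D)] Let $D$ be commutative, and write $\rho'=\rho\otimes(\chi_V^{-1}\chi_W)(\det)$. Then $r_k(\omega)$ has an increasing filtration with subquotients
\[K_a=\Ind_{P_{(a,k-a)}\times G(W_k)\times Q_{k-a}}^{G_k\times G(W_k)\times H(V)}\bigl(Z_a(\eta_V)\otimes S_{k-a}\otimes\omega_{W_k,V_{k-a}}\bigr),\quad0\le a\le k,\]
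where $K_a=0$ if $k-a>q_V$. Here $S_j$ is a twist of $C_c^\infty(G_j)$ with $(S_j\otimes\rho^\vee)_{G_j}\cong(\rho')^*$ for irreducible $\rho$. See \cite{Ku} and \cite[Lemma 3.1]{GT}.
\end{enumerate}

The next proposition is the doubling see-saw argument of \cite{GT} and \cite{GS}, combined with Theorem \ref{T:Psi}.

\begin{prop}\label{P:up}
Assume that $R$ is a quotient of $I(\eta)$ for a regular $\eta\in\{\eta_V,\eta_V^*\}$. Let $\pi\otimes\tau$ be an irreducible quotient of $\omega$. Then $\theta(\pi)\cong\tau$, $\theta(\tau)\cong\pi$ and $[\Theta(\tau):\pi]=1$. If $\pi$ is semistable, then $\Theta(\tau)\cong\pi$.
\end{prop}

\begin{proof}
Write $\theta(\pi)=\bigoplus_i\tau_i$ with $\tau_i$ irreducible. Up to the twist by $\chi_V(\det)$, the space $(R\otimes\pi^\vee)_{G(W)}$ is $(\Theta(\pi)\otimes\overline\omega)_{H(V)}$, which surjects onto $\bigoplus_i\overline\Theta(\tau_i^\vee)$. Dualizing gives
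\[\bigoplus_i\overline\Theta(\tau_i^\vee)^\vee\hra\Psi(\pi).\]
Each summand is non-zero by (B). By Theorem \ref{T:Psi}, $\Psi(\pi)$ has socle $\pi$, contains $\pi$ once, and equals $\pi$ if $\pi$ is semistable. Hence $\theta(\pi)\cong\tau$. Moreover $\overline\Theta(\tau^\vee)$ has cosocle $\pi^\vee$, contains it once, and is irreducible if $\pi$ is semistable.

In particular $\pi^\vee\otimes\tau^\vee$ is a quotient of $\overline\omega$. The hypothesis holds for $\overline\omega$ and the character $\overline\eta=(\eta^*)^{-1}$. The prefixes of $\pi^\vee$ are the $(\sigma^*)^\vee$ with $\sigma$ a prefix of $\pi$, so $\pi^\vee$ is semistable for $\overline\eta$ if $\pi$ is semistable for $\eta$. Repeating the argument for $\overline\omega$ gives the assertions on $\Theta(\tau)$.
\end{proof}

By (C) the proposition applies when $t\ge0$, which can be arranged by exchanging $W$ and $V$. This proves Howe duality, and multiplicity one for lifts to the larger group. It remains to treat lifts to the smaller group. For quaternionic pairs, the following lemma shows that Proposition \ref{P:up} applies in both directions. The structure of $I(\eta_V)$ is known from \cite{Ya}, but the argument is short.

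\begin{lemma}\label{L:quat}
If $D$ is a quaternion algebra, the hypothesis of Proposition \ref{P:up} holds for every $t$.
\end{lemma}

\begin{proof}
Here $t\in\frac12+\ZZ$, so $\eta_V^*\notin\eta_V\nu^{\ZZ}$ and both characters are regular. Put $\xi_i=\eta_V\nu^{i-(n+1)/2}$. By \eqref{E:GL}, the Siegel Jacquet module of the $G(W\oplus W^-)$-representation $I(\eta_V)$ consists of irreducible representations $\sigma_0,\dots,\sigma_n$, where $\sigma_i$ has cuspidal support $\xi_1+\dots+\xi_i+\xi_{i+1}^*+\dots+\xi_n^*$. These supports are distinct, so the Jacquet module is semisimple. Every constituent of $I(\eta_V)$ accounts for at least one $\sigma_i$.

For $i\ge1$, the minimal Jacquet module of $\sigma_i$ contains a character with last entry $\xi_i$. If $\xi_i\rtimes\mathbf1$ is irreducible, the constituent containing this character also contains the one obtained by changing the last entry to $\xi_i^*$. Then $\sigma_i$ and $\sigma_{i-1}$ belong to the same constituent. By \cite{Si}, $\chi_V\nu^s\rtimes\mathbf1$ is reducible for at most one pair $\pm s$ of real numbers. As $\xi_i\ne\xi_j^*$ for all $i,j$, at most one $\xi_i\rtimes\mathbf1$ is reducible. So $I(\eta_V)$ has length at most two.

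By (C), a non-zero $R$ is therefore either $I(\eta_V)$ or an irreducible subrepresentation of it. In the second case $\sigma_n=\eta_V(\det)$ is a direct summand of its Jacquet module, and second adjointness gives $I(\eta_V^*)\sra R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:theta}]
By the above, we only have to show that $[\Theta(\pi):\theta(\pi)]=1$ when $D$ is commutative and $t$ is a positive integer. We define weights by $\chi_V\nu^{\pm t/2}$ on the side of $W$, and by $\chi_W\nu^{\pm t/2}$ on the side of $V$. Then $\rho\mapsto\rho'$ preserves weights and negativity.

Let $\rho$ be negative and let $\lambda$ have finite length. As in Step 2 of the proof of Proposition \ref{P:commute}, there is no non-zero map $K_a\to\rho\otimes\lambda$ for $a\ge1$. Hence (D) gives a surjection
\begin{equation}\label{E:Kudla}
(\rho')^*\rtimes\Theta(\lambda)\sra\Theta(\rho\rtimes\lambda),
\end{equation}
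where $\Theta(\lambda)$ is the lift for the pair $(W_k,V_k)$, and is $0$ if $k>q_V$. The same holds with $W$ and $V$ exchanged.

\emph{Step 1: if $\pi$ is semistable, so is $\Theta(\pi)$.} This is the analogue of the preservation of reducedness in \cite{Wu}. Suppose it fails, and let $\rho'\otimes\lambda$ be an irreducible quotient of $r_e(\Theta(\pi))$ for $e=e(\Theta(\pi))$. As in Lemma \ref{L:class}, $\rho'$ is negative, and $w(\rho')<0$. There is a non-zero map $\Theta(\pi)\to\rho'\rtimes\lambda$, so $\pi$ is a quotient of $\Theta(\rho'\rtimes\lambda)$. By \eqref{E:Kudla} it is a quotient of $\rho^*\rtimes\Theta(\lambda)$. By second adjointness $\rho$ is a prefix of $\pi$, a contradiction.

\emph{Step 2: if $\pi$ is semistable, the composition factors of $\Theta(\pi)$ are pairwise inequivalent.} Let $V'$ be the sum of $V$ and $t$ hyperbolic planes, and let $\Theta'(\pi)$ be the lift of $\pi$ to $H(V')$. Passing from $V$ to $V'$ replaces $t$ by $-t$ and does not change the weights. So $\Theta'(\pi)$ is semistable by the argument of Step 1. By Proposition \ref{P:up} for the pair $(V',W)$, it is zero or irreducible.

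Now apply (D) to the Jacquet module $r_t(\omega_{W,V'})$ taken along $H(V')$. Its top quotient is $\chi_W(\det)\otimes\omega_{W,V}$. Thus $\Theta(\pi)$ is a quotient of $E(\Theta'(\pi))/xE(\Theta'(\pi))$, where $E$ is defined by the singular character $\chi_W\nu^{-t/2}$. This representation is multiplicity-free by Proposition \ref{P:string}.

\emph{Step 3: the general case.} Write $\pi=L(\rho,\pi_0)$. Since $\pi\hra\rho\rtimes\pi_0$, the map \eqref{E:Kudla} gives a surjection
\[\Pi=(\rho')^*\rtimes\Theta(\pi_0)\sra\Theta(\pi).\]
Put $e=e(\rho')$. By Step 1 and Lemma \ref{L:class}(1), $[r_e(\Pi)]=[\rho'\otimes\Theta(\pi_0)]$, and by Step 2 this class is multiplicity-free. On the other hand $r_e(\theta(\pi))\ne0$ by second adjointness, because $\theta(\pi)$ is a quotient of $\Pi$. As $r_e$ is exact, $\theta(\pi)$ occurs exactly once in $\Pi$, and hence exactly once in $\Theta(\pi)$.
\end{proof}

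\begin{thebibliography}{KR2}
\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup. 10 (1977).
\bibitem[CZ]{CZ} R.~Chen and J.~Zou, \emph{Big theta equals small theta generically}, arXiv:2309.06343.
\bibitem[D1]{D1} J.~Droschl, \emph{Proof of a conjecture of Kudla and Rallis on quotients of degenerate principal series}, Adv. Math. 464 (2025), 110145.
\bibitem[D2]{D2} J.~Droschl, \emph{A note on the Howe Duality conjecture for symplectic-orthogonal and unitary pairs}, arXiv:2502.11551.
\bibitem[GS]{GS} W.~T. Gan and B.~Sun, \emph{The Howe duality conjecture: quaternionic case}, Progr. Math. 323 (2017), 175--192.
\bibitem[GT]{GT} W.~T. Gan and S.~Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016), 473--493.
\bibitem[GW]{GW} Z.~Geng and K.~Wu, \emph{Multiplicity one property for archimedean theta correspondence}, arXiv:2609.26630.
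\bibitem[Ha]{Ha} M.~Hanzer, \emph{On the Mui\'c conjecture II: the structure of the big theta lift}, arXiv:2612.09534.
\bibitem[HM]{HM} M.~Hanzer and G.~Mui\'c, \emph{Parabolic induction and Jacquet functors for metaplectic groups}, J. Algebra 323 (2010).
\bibitem[Kl]{Kl} A.~Kleshchev, \emph{Cuspidal systems for affine Khovanov--Lauda--Rouquier algebras}, arXiv:1210.6556.
\bibitem[Ku]{Ku} S.~Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).
\bibitem[KR1]{KR1} S.~Kudla and S.~Rallis, \emph{Ramified degenerate principal series representations for $\mathrm{Sp}(n)$}, Israel J. Math. 78 (1992).
\bibitem[KR2]{KR2} S.~Kudla and S.~Rallis, \emph{On first occurrence in the local theta correspondence}, in: Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem[Li]{Li} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II. Analyse harmonique locale}, Ann. Sci. \'Ec. Norm. Sup. 45 (2012).
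\bibitem[Mi]{Mi} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup. 41 (2008).
\bibitem[MS]{MS} A.~M\'inguez and V.~S\'echerre, \emph{Repr\'esentations banales de $\GL_m(D)$}, Compos. Math. 149 (2013).
\bibitem[Si]{Si} A.~Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem[SZ]{SZ} B.~Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Ta]{Ta} M.~Tadi\'c, \emph{Structure arising from induction and Jacquet modules of representations of classical $p$-adic groups}, J. Algebra 177 (1995).
\bibitem[TW]{TW} P.~Tingley and B.~Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, arXiv:1210.6921.
\bibitem[W1]{W1} J.-L. Waldspurger, \emph{D\'emonstration d'une conjecture de dualit\'e de Howe dans le cas $p$-adique, $p\ne2$}, Israel Math. Conf. Proc. 2 (1990).
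\bibitem[W2]{W2} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Wu]{Wu} K.~Wu, \emph{On irreducibility and multiplicity one property for non-archimedean type-II theta lifting}, arXiv:2609.39683.
\bibitem[Ya]{Ya} S.~Yamana, \emph{Degenerate principal series representations for quaternionic unitary groups}, Israel J. Math. 185 (2011).
\bibitem[Ze]{Ze} A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup. 13 (1980).
\end{thebibliography}

\end{document}
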